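\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{defn}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\w}{\bm{w}}
\newcommand{\pa}{\partial}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\title[An explicit improvement of Pleijel's constant]{An explicit improvement of Pleijel's constant, uniform over chain domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $m$-th Neumann eigenfunction of a planar chain domain has at most $0.685\,m+C$ nodal domains, with $C$ independent of $m$ and of the widths of the necks. The same estimate holds on Lipschitz domains. Pleijel's constant is $0.6916\ldots$, and the best explicit improvement known to us, due to Bourgain, lowers it by about $3\cdot10^{-9}$. The proof rests on a new lower bound for spectral partitions with cells of arbitrary shape, obtained from Jenkins--Strebel differentials.
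\end{abstract}

\maketitle

\section{Introduction}

How many nodal domains can a Laplace eigenfunction have? In this article we lower the constant in the classical asymptotic answer for planar domains, with an error term that stays bounded when parts of the domain become thin.

Let $\Omega\subset\R^2$ be a bounded domain of area $|\Omega|$, and let $0=\mu_1<\mu_2\le\dots$ be the eigenvalues of the Neumann problem
\[
-\Delta u_m=\mu_m u_m\ \text{ in }\Omega,\qquad \pa_n u_m=0\ \text{ on }\pa\Omega,
\]
understood in the weak sense. We write $\nu(u_m)$ for the number of components of $\{u_m\ne0\}$. Courant's theorem gives $\nu(u_m)\le m$, and $\mu_m$ is \emph{Courant sharp} when some eigenfunction attains equality. Let $j=2.4048\ldots$ be the first positive zero of the Bessel function $J_0$.

Beck, Canzani and Marzuola \cite{BCM} studied \emph{chain domains} $\Omega(\w)$, in which finitely many fixed curvilinear polygons are connected by necks whose widths $\w$ may be arbitrarily small. They proved that
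\begin{equation}\label{e:pleijel}
\limsup_{m\to\infty}\frac{\nu(u_m)}{m}\le\frac4{j^2}=0.69166\ldots
\end{equation}
on each $\Omega(\w)$, and that $|\Omega(\w)|\mu_m$ is bounded independently of $\w$ whenever $\mu_m$ is Courant sharp.

We work with the larger class of \emph{$K$-admissible} domains. These are covered by at most $K$ bi-Lipschitz images of rectangles, with no restriction on how thin the rectangles are (see Definition~\ref{d:adm}). Every bounded Lipschitz domain is $K$-admissible for some $K$, and a single $K$ serves for all the chain domains built on one base domain. We prove the following.

\begin{thm}\label{t:main}
For each $K\ge1$ there is $C>0$ such that, on every $K$-admissible domain $\Omega$, every Neumann eigenfunction $u_m$ satisfies
\begin{equation}\label{e:main}
\nu(u_m)\le 0.685\,m+C.
\end{equation}
Moreover, if $\mu_m$ is Courant sharp, then $m\le C$ and $|\Omega|\mu_m\le C$. In particular, these bounds hold on the chain domains $\Omega(\w)$ with $C$ independent of $\w$.
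\end{thm}

The constant in \eqref{e:pleijel} equals $4\pi/H$, where
\[
H:=\pi j^2=18.1684\ldots
\]
is the constant in the Faber--Krahn inequality $\lambda_1(D)|D|\ge H$ for the first Dirichlet eigenvalue. Our gain comes from the next theorem, which says that disjoint sets cannot all come close to equality while filling a square.

\begin{thm}\label{t:pack}
If $D_1,\dots,D_n$ are pairwise disjoint nonempty open subsets of a square $S$, then
\[
\max_i\lambda_1(D_i)\ge 18.346\,\frac n{|S|}.
\]
\end{thm}

Note that $4\pi/18.346=0.68496\ldots$. Nothing is assumed about the shape or topology of the $D_i$, so the theorem also applies to the Dirichlet problem and to spectral minimal partitions.

\begin{cor}\label{c:dir}
Let $\Omega\subset\R^2$ be any bounded open set. Its Dirichlet eigenfunctions $v_m$ satisfy $\limsup\nu(v_m)/m<0.685$. If $\mathfrak L_n(\Omega)$ is the infimum of $\max_i\lambda_1(D_i)$ over families of $n$ disjoint open subsets of $\Omega$, then $\liminf|\Omega|\mathfrak L_n(\Omega)/n\ge18.346$.
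\end{cor}

\begin{remark}
The regular hexagon of unit area has $\lambda_1\approx18.59$, and the constant in Theorem~\ref{t:pack} cannot exceed this value. The theorem thus covers about $42\%$ of the distance from Faber--Krahn to the honeycomb. We do not reach the honeycomb value, which would give $0.676$ in \eqref{e:main}, nor the value $2/\pi$ conjectured for nodal domains by Polterovich \cite{Pol}.
\end{remark}

\subsection{Prior results}

Pleijel \cite{Ple} proved \eqref{e:pleijel} for Dirichlet eigenfunctions. The Neumann case is due to Polterovich \cite{Pol} for piecewise analytic domains, to L\'ena \cite{Len} for $C^{1,1}$ domains, and, after \cite{BCM}, to De Ponti, Farinelli and Violo \cite{DFV} for uniform domains, which include Lipschitz domains. Geometric bounds on Courant sharp Neumann eigenvalues of $C^2$ domains were given by Gittins and L\'ena \cite{GL}. These degenerate as a neck closes.

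Bourgain \cite{Bou} and Steinerberger \cite{Ste} showed that the constant $4/j^2$ is not optimal. Both combine a stability estimate for Faber--Krahn with the fact that discs do not tile the plane. Bourgain's gain is explicit and is about $3\cdot10^{-9}$. Improvements by an unspecified positive amount were then obtained on manifolds by Donnelly \cite{Don}, for Neumann and Robin conditions on $C^{1,1}$ domains by Hassannezhad and Sher \cite{HS}, and on Lipschitz domains by Gittins, Hassannezhad, L\'ena and Sher \cite{GHLS}. We know of no explicit gain larger than Bourgain's. The gain in Theorem~\ref{t:main} exceeds $6.6\cdot10^{-3}$.

For spectral partitions, the honeycomb is conjectured to be asymptotically optimal \cite{CL,BH}. Sharp hexagonal bounds are available for convex cells, through the work of Bucur, Fragal\`a, Velichkov and Verzini \cite{BFVV} and Li's recent preprint on the polygonal Faber--Krahn inequality \cite{Li}. They do not apply to nodal domains, which need not be convex. For general cells, Cen \cite{Cen} finds the rate at which the optimal sum of eigenvalues approaches its limit, without identifying the limit.

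We borrow several ideas. The comparison of superlevel sets with Bessel functions follows Payne and Rayner \cite{PR} and Chiti \cite{Chi}. The isoperimetric use of holes that contain another cell appears in \cite{Bou}. Adding edge terms that cancel between neighbouring cells, and then applying Euler's formula, is modelled on Hales's proof of the honeycomb theorem \cite{Hal}. The separation of bulk and boundary nodal domains by cut-off functions comes from \cite{Len,GL,BCM}.

\section{Admissible domains}

We first define the domains in Theorem~\ref{t:main} and record the one property of them that we need.

\begin{defn}[Admissible domain]\label{d:adm}
A bounded connected open set $\Omega\subset\R^2$ is \emph{$K$-admissible} if there are at most $K$ maps $\Theta:R\to\Omega$ whose images cover $\Omega$ up to a null set, where each $R$ is an open rectangle with sides at most $|\Omega|^{1/2}$ and
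\[
K^{-1}|y-y'|\le|\Theta(y)-\Theta(y')|\le K|y-y'|\qquad(y,y'\in R).
\]
\end{defn}

A chain domain $\Omega(\w)$ in the sense of \cite{BCM} is a union of finitely many fixed piecewise smooth domains without cusps and of necks $\mathcal G_i([0,L_i]\times I_i)$. The base domain fixes the maps $\mathcal G_i$, which are smooth embeddings of $[0,L_i]\times[-1,1]$ with nonvanishing Jacobian. The widths $\w=\{I_i\}$ are open subintervals of $(-1,1)$ containing $0$.

\begin{lem}\label{l:chain}
Every bounded Lipschitz domain is $K$-admissible for some $K$. For each base domain there is $K$ such that every $\Omega(\w)$ is $K$-admissible.
\end{lem}

\begin{proof}
A Lipschitz domain is a finite union of interior squares and of sets that, after a rigid motion, have the form $\{|x|<r,\ f(x)<y<f(x)+r'\}$ with $f$ Lipschitz. All of these are bi-Lipschitz images of rectangles. This applies to the fixed pieces of a chain domain. Each $\mathcal G_i$ is bi-Lipschitz, and restricting it to $(0,L_i)\times I_i$ does not increase its constant. Finally, $|\Omega(\w)|$ is bounded below, so a bounded number of subdivisions gives rectangles of the required size.
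\end{proof}

\begin{remark}[Notation]
Theorem~\ref{t:main} is invariant under dilations, so from now on admissible domains have $|\Omega|=1$. Constants $C^*\ge1$ depend only on $K$ and may change from line to line. We set $\Omega_\delta=\{x\in\Omega:\dist(x,\pa\Omega)<\delta\}$.
\end{remark}

\begin{lem}\label{l:layer}
Let $\Omega$ be $K$-admissible and $0<r\le\min\{1,\delta\}$. Then $|\Omega_\delta|\le C^*\delta$, and there is a subspace of $H^1(\Omega)$, of codimension at most $C^*\delta r^{-2}$, on which
\[
\int_{\Omega_\delta}f^2\le C^*r^2\int_\Omega|\nabla f|^2 .
\]
\end{lem}

\begin{proof}
Each $\Theta$ extends to $\overline R$, and $\Theta(R)$ is open with boundary in $\Theta(\pa R)$. A segment from a point of $\Theta(R)$ to $\pa\Omega$ must meet this boundary. Hence $\Theta^{-1}(\Omega_\delta)$ lies within $K\delta$ of $\pa R$, which gives the area bound.

Cut each side of $R$, of length $a$ say, into $\lceil a/r\rceil$ equal parts. At most $C^*\delta r^{-2}$ of the resulting small rectangles come within $K\delta$ of $\pa R$. Require $f\circ\Theta$ to have mean zero on each of them, apply the Poincar\'e inequality there, and sum.
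\end{proof}

Since $\Omega_1=\Omega$, the lemma also shows that the Neumann spectrum is discrete.

\section{Strategy and ingredients for the proof of Theorem \ref{t:main}}

\subsection{Outline of the proof}

We localize the nodal domains to the squares of a grid. Theorem~\ref{t:pack} counts those attached to interior squares, and Lemma~\ref{l:layer} counts the rest (Section~\ref{s:count}). A lower bound on the counting function then gives Theorem~\ref{t:main} (Section~\ref{s:end}).

Most of the work lies in Theorem~\ref{t:pack}, which we reduce to a statement in conformal geometry.

\begin{defn}[Ring]
A \emph{ring} is a pair $(E,U)$ of planar Jordan domains with analytic boundaries and $\overline E\subset U$. Its \emph{height} is the number $\tau$ for which $U\setminus\overline E$ is conformally equivalent to $\{e^{-\tau}<|\zeta|<1\}$. The modulus of this annulus is $\tau/2\pi$.
\end{defn}

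Carleman's inequality \cite{Car} states that $|U|\ge e^{2\tau}|E|$, with equality for concentric discs. In Section~\ref{s:cell} we replace each cell with $\lambda_1\le1$ by a ring for which $e^{2\tau}|E|$ is nearly $H$, unless the cell has area to spare. In Section~\ref{s:rings} we improve Carleman's inequality for disjoint rings. Strebel's theorem replaces the rings by a tiling in which neighbouring conformal parametrizations agree along each edge up to an affine map. The tiles have at most six sides on average, and an edge cannot bulge outward from both of its tiles. A Fourier series argument turns this into a gain in area.

\subsection{Partition of the domain}\label{s:part}

Given $\mu\ge1$, set
\[
\ell=\mu^{-1/5},\qquad \delta=\mu^{-2/5},\qquad \mu'=\mu+5\delta^{-2}=\mu+5\mu^{4/5}.
\]
Enlarge each square of a grid of mesh $\ell$ to a concentric open square $S$ of side $\ell+\delta$. Products of one-dimensional sine and cosine transitions give Lipschitz functions $\chi_S$, vanishing outside $S$, with
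\[
\sum_S\chi_S^2=1,\qquad \sum_S|\nabla\chi_S|^2\le 2(\pi/2\delta)^2\le5\delta^{-2}.
\]
Call $S$ \emph{interior} if $\overline S\subset\Omega$. There are at most $|\Omega|\ell^{-2}$ interior squares. Let $\chi_\pa=(\sum\chi_S^2)^{1/2}$, where the sum is over the other squares. Then $\chi_\pa$ vanishes on $\Omega\setminus\Omega_{3\ell}$. The family $\mathcal X$ consisting of $\chi_\pa$ and the interior $\chi_S$ still satisfies both displayed properties.

\subsection{Classification of the nodal domains}\label{s:class}

Let $u$ be a Neumann eigenfunction with eigenvalue at most $\mu$. For a nodal domain $D$, write $u_D=u\mathbf 1_D$.

\begin{lem}\label{l:class}
For each nodal domain $D$ there is $\chi\in\mathcal X$ such that $\chi u_D\not\equiv0$ and
\begin{equation}\label{e:class}
\int_\Omega|\nabla(\chi u_D)|^2\le\mu'\int_\Omega(\chi u_D)^2 .
\end{equation}
\end{lem}

\begin{proof}
The function $u_D$ is locally Lipschitz in $\Omega$ with gradient $\mathbf 1_D\nabla u$, so $u_D\in H^1(\Omega)$. Testing the equation with $u_D$ gives $\int|\nabla u_D|^2\le\mu\int u_D^2$. Therefore
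\[
\sum_{\chi}\int|\nabla(\chi u_D)|^2=\int|\nabla u_D|^2+\int u_D^2\sum_\chi|\nabla\chi|^2\le\mu'\sum_\chi\int(\chi u_D)^2 .\qedhere
\]
\end{proof}

We call $D$ a \emph{bulk} nodal domain if one can take $\chi=\chi_S$ for an interior square $S$, and a \emph{boundary} nodal domain otherwise.

\section{Estimates on a single cell}\label{s:cell}

In this section $D_1,\dots,D_n$ are disjoint, bounded, connected open sets with smooth boundaries and $\lambda_1(D_i)\le1$. By Faber--Krahn, $|D_i|\ge H$. The cost of using a thin ring will be measured by the increasing function
\[
b(x)=\frac{(1.06x)^3}{1-(1.06x)^3},\qquad 0\le x\le e^{-1/5}.
\]

\begin{prop}[Rings from cells]\label{p:cell}
There are numbers $\tau_i>\frac1{10}$ and rings $(E_i,U_i)$ of height at least $\tau_i$, with the $U_i$ pairwise disjoint and $\overline{U_i}$ in the convex hull of $D_i$, such that
\[
e^{2\tau_i}|E_i|-0.343\,b(e^{-2\tau_i})\ge H-\eta_i,\qquad \eta_i:=0.07+0.507\,(|D_i|-H).
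\]
\end{prop}

\subsection{Two one-variable lemmas}

Let $Q(s)=\sqrt s\,J_0(\sqrt s)/(2J_1(\sqrt s))$ and $\gamma(s)=-1/(2Q'(s))$.

\begin{lem}\label{l:bessel}
On $[0,j^2]$ the function $Q$ decreases from $1$ to $0$, and
\[
s(\gamma-2)=4\gamma\,Q(1-Q),\qquad 2\le\gamma\le4-\frac s3 .
\]
\end{lem}

\begin{proof}
The Bessel recurrences give $Q'=Q(1-Q)/s-\frac14$, which is the stated identity. The expansion $Q=1-\sum_{k\ge1}\sigma_ks^k$ converges on $[0,j^2]$, because the zeros of $J_1$ are real and the first positive one exceeds $j$. The differential equation gives $\sigma_1=\frac18$ and $(k+1)\sigma_k=\sum_{l=1}^{k-1}\sigma_l\sigma_{k-l}$ for $k\ge2$. Hence all $\sigma_k$ are positive, so $Q$ decreases and $\gamma\ge2$.

The next four coefficients are $\frac1{192},\frac1{3072},\frac1{46080},\frac{13}{8847360}$, so
\[
\frac1\gamma\ge\frac14+\frac s{48}+\frac{s^2}{512}+\frac{s^3}{5760}+\frac{s^4}{69120}.
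\]
The product of the right side with $4-s/3$ is $1+s^2(180+9s-s^3)/207360$. This is at least $1$ for $0\le s\le6$.
\end{proof}

Set $x_0=\sqrt{2/3}<e^{-1/5}$ and $W_g(x)=x^2e^{g(1-x)}$. For $0\le g\le1$, the function $W_g$ increases from $0$ to $1$ on $[0,1]$, and $W_g(x_0)\ge\frac23$.

\begin{lem}\label{l:int}
If $0<\eta<H$ and $g=(H-\eta)/6\pi$, then
\[
I(g):=\int_0^{x_0}\big(1-\tfrac32W_g\big)_+\,db\le0.2+0.04\,\eta .
\]
\end{lem}

\begin{proof}
Let $g_0=H/6\pi=0.9638\ldots$ and $f=\frac32W_{g_0}$. We have $f(0.711)>1$. The derivative $f'$ is largest at $x=(2-\sqrt2)/g_0$, where it is less than $1.89$. Thus $(1-f)_+\le1.89\,(0.711-x)_+$. With $y=(1.06\cdot0.711)^3<0.43$, we get
\[
I(g_0)\le1.89\int_0^{0.711}b\,dx\le1.89\cdot0.711\Big(\frac y4+\frac{y^2}7+\frac{y^3}{10(1-y)}\Big)<0.2 .
\]
Next, $\frac32W_g=fe^{-(g_0-g)(1-x)}\ge\min\{f,1\}-(g_0-g)(1-x)$. Since $b(x)/x^3$ increases and $b(x_0)<1.85$,
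\[
I(g)-I(g_0)\le\frac\eta{6\pi}\int_0^{x_0}(1-x)\,db\le\frac\eta{6\pi}\Big(1-x_0+\frac{x_0}4\Big)b(x_0)\le0.04\,\eta.\qedhere
\]
\end{proof}

\subsection{A branch of superlevel sets}

Fix $D=D_i$, and let $u>0$ be its first Dirichlet eigenfunction, with eigenvalue $\lambda\le1$. By Hopf's lemma the critical set of $u$ is compact in $D$. A real analytic function has finitely many critical values on a compact set \cite{SS}, so this is true of $u$. Its level sets have measure zero.

We select a decreasing family of components $C_t$ of $\{u>t\}$, starting with $C_0=D$. Between critical values the component is continued in the unique way. At a critical value $t_c$, consider the components of $\{u>t_c\}$ that lie in all earlier $C_t$. If there are none, we stop and put $T=t_c$. Otherwise we let $C_{t_c}$ be one on which the mean of $u$ is largest. For $0\le t<T$ define
\[
A=|C_t|,\qquad F=\lambda\int_{C_t}u,\qquad q=\frac{tA}F,\qquad \Phi=\pi\,Q^{-1}(\min\{q,1\})\in[0,H].
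\]
On the disc of radius $j$ one has $\Phi=A$ at every level. In general $\Phi=H$ at $t=0$, and $\Phi\to0$ as $t\to T$, because $q\ge t/T$ near $T$. At a critical value, $A$ can only jump down. By our choice of component, $\Phi$ can only jump up.

We use a variable $\tau$ with $d\tau=2\pi\,dt/F$ and denote $d/d\tau$ by a dot. At a regular level, $F=\int_{\pa C_t}|\nabla u|$. The coarea formula, Cauchy--Schwarz and the isoperimetric inequality give
\begin{equation}\label{e:a}
a:=-\dot A=\frac F{2\pi}\int_{\pa C_t}\frac1{|\nabla u|}\ge\frac{\operatorname{Length}(\pa C_t)^2}{2\pi}\ge2A .
\end{equation}
Also $\dot F=-\lambda ta$, so $\dot q\le\frac A{2\pi}-q(1-q)\frac aA$. Where $\Phi>0$ we have $\dot\Phi=-2\pi\gamma\dot q$, with $\gamma=\gamma(\Phi/\pi)$. There Lemma~\ref{l:bessel} yields
\begin{equation}\label{e:Phi}
\dot\Phi\ge-\gamma A+(\gamma-2)\,\Phi\,\frac a{2A}.
\end{equation}

For regular $t>0$, let $U_t$ be the Jordan domain bounded by the outer boundary curve of $C_t$. These domains decrease with $t$. Let $t_*$ be the supremum of the regular $t$ for which $U_t$ meets a cell other than $D$, with $t_*=0$ if there is no such level.

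\begin{lem}\label{l:branch}
We have $\Phi\le A$ on $[0,T)$. If $|D|<3H$, then $t_*<T$, and $3\Phi-A\ge3H-|D|$ at $t=t_*$.
\end{lem}

\begin{proof}
Where $\Phi>A$, \eqref{e:a} and \eqref{e:Phi} give $\dot\Phi-\dot A\ge(\gamma-2)(\Phi-A)\ge0$. So if $\Phi-A$ were ever positive, it would be nondecreasing from then on. This contradicts $\Phi\to0$.

The quantity $V=3\Phi-A$ starts at $3H-|D|>0$. Let $t<t_*$ be a regular level with $V>0$, so that $A<3\Phi\le3H$. A hole of $C_t$ contains another cell, and so has area at least $H$. Apply the isoperimetric inequality to the outer curve and to this hole:
\[
a\ge2\big(\sqrt{A+H}+\sqrt H\big)^2\ge6A .
\]
Then \eqref{e:Phi} gives $\dot\Phi\ge-\gamma A+3(\gamma-2)\Phi\ge-2A$, and so $\dot V\ge a-6A\ge0$. The jumps of $V$ are upward as well. Hence $V$ is nondecreasing up to $t_*$, and $t_*=T$ is impossible because $\Phi\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{p:cell}}

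For $D=D_i$ we find a ring such that $\pa U_i\subset D_i$ and $U_i$ meets no other cell. This makes the $U_i$ disjoint. Indeed, Jordan domains with disjoint boundaries are disjoint or nested, and each $U_l$ meets $D_l$.

Write $d=|D|-H$ and $\eta=\eta_i$. If $\eta\ge H$, two concentric discs in $D$ with a sufficiently large ratio of radii will do. So assume that $G_*:=H-\eta>0$. Then $|D|<3H$ and Lemma~\ref{l:branch} applies. Normalize $\tau$ to vanish at $t_*$, and set
\[
x=e^{-2\tau},\qquad G=e^{2\tau}A,\qquad \Psi=e^{2\tau}\Phi .
\]
By \eqref{e:a} and Lemma~\ref{l:branch}, $G$ is nonincreasing, $\Psi\le G$, and at $\tau=0$
\begin{equation}\label{e:start}
G(0)\ge\Psi(0)\ge\tfrac32\Psi(0)-\tfrac12G(0)\ge H-\tfrac12d>G_* .
\end{equation}
We claim that there is a regular level $t>t_*$ at which
\begin{equation}\label{e:claim}
x\le x_0\qquad\text{and}\qquad G>G_*+0.343\,b(x).
\end{equation}

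Suppose not. Let $g=G_*/6\pi$ and $W=W_g(x)$. As long as $\Psi\ge G_*$, Lemma~\ref{l:bessel} gives $\gamma\le4-2gx=-\dot W/W$, while \eqref{e:a} and \eqref{e:Phi} give $\dot\Psi\ge-\gamma(G-\Psi)$. Therefore
\[
\frac d{d\tau}\big[W(\Psi-G_*)\big]\ge\dot W\,(G-G_*).
\]
Let $x_1\le x_0$ satisfy $W_g(x_1)=\frac23$. We bound $G-G_*$ by $G(0)-G_*$ for $x\ge x_1$, and by $0.343\,b(x)$ for $x<x_1$. Both bounds are nonnegative, and $\int_0^{x_1}b\,dW_g=\frac23I(g)$. Since $\Psi$ only jumps up, integration gives
\begin{align*}
W(\Psi-G_*)&\ge\Psi(0)-G_*-\tfrac13\big(G(0)-G_*\big)-\tfrac23\cdot0.343\,I(g)\\
&\ge\tfrac23\big(\eta-\tfrac12d-0.343\,(0.2+0.04\eta)\big),
\end{align*}
where we used \eqref{e:start} and Lemma~\ref{l:int}. The right side is a positive constant, because $0.98628\,\eta\ge0.069+\frac12d$. It follows that $\Psi>G_*$, and the estimate persists, all the way to $t=T$. As $x\Psi=\Phi\to0$, we get $x\to0$ and $W\to0$. The estimate then forces $\Psi\to\infty$, which contradicts $\Psi\le G(0)$. This proves \eqref{e:claim}.

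Take a regular $t'\in(t_*,t)$ and the ring $(U_t,U_{t'})$. The modulus of its annulus is the infimum of $\int\rho^2$ over metrics $\rho$ in which every separating curve has length at least $1$. For such $\rho$,
\[
\int\rho^2\ge\int_{t'}^t\int_{\pa U_s}\frac{\rho^2}{|\nabla u|}\,ds\ge\int_{t'}^t\frac{ds}{F(s)} .
\]
So the height is at least $\tau_i:=\tau(t)-\tau(t')$. For $t'$ close to $t_*$, \eqref{e:claim} gives $\tau_i>\frac1{10}$ and the required inequality. \qed

\section{Estimates on disjoint rings}\label{s:rings}

Here we prove the improved form of Carleman's inequality and deduce Theorem~\ref{t:pack}.

\begin{prop}[Area of a packing of rings]\label{p:rings}
Let $(E_i,U_i)$, $1\le i\le n$, be rings of height at least $\tau_i>\frac1{10}$, with the $U_i$ pairwise disjoint and contained in a square $S$. Set $x_i=e^{-2\tau_i}$ and $G_i=e^{2\tau_i}|E_i|$. Then
\[
|S|\ge\sum_{i=1}^n\Big(G_i-0.06\,(H-G_i)_+-0.343\,b(x_i)+0.3474\Big).
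\]
\end{prop}

\subsection{Replacing the rings by a tiling}

We use Strebel's solution of the moduli problem \cite[\S21]{Str}. The last assertion below follows from the extremal property \cite[Theorem 20.4]{Str}.

\begin{thm}[Strebel]\label{t:strebel}
On a closed Riemann surface of genus at least $2$, take $n$ disjoint simple closed curves that are noncontractible and pairwise nonhomotopic, and numbers $m_1,\dots,m_n>0$. There is a holomorphic quadratic differential $\varphi$, unique up to a positive factor, with the following property. Its zeros and critical horizontal trajectories form a finite graph. The complement of this graph consists of $n$ cylinders swept out by closed horizontal trajectories, one in each given homotopy class, with moduli $cm_1,\dots,cm_n$ for some $c>0$. If the surface contains disjoint annuli in these classes with moduli at least $m_i$, then $c\ge1$.
\end{thm}

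Identify opposite sides of $S$ to obtain a flat torus $\mathbb T$.

\begin{lem}\label{l:tiling}
There is a graph in $\mathbb T$ with at most $3n$ edges whose faces are $n$ open topological discs $\mathcal F_i\supset \overline{E_i}$, with the following properties.
\begin{enumerate}
\item A lift of $\mathcal F_i\setminus E_i$ to $\mathbb C$ is the image of a conformal map $z_i$ defined on $\{e^{-\tau_i'}\le|\zeta|<1\}$, with $\tau_i'\ge\tau_i$. The inner circle goes to $\pa E_i$, and $z_i$ extends continuously to $|\zeta|=1$.
\item The unit circle of each face is divided into arcs, called \emph{sides}, and each edge corresponds to two sides. The edge has a parameter $s\in[-\frac12,\frac12]$ in which these sides are $\arg\zeta=\alpha_0+\theta s$ and $\arg\zeta=\alpha_0'-\theta's$, where $\theta,\theta'$ are their lengths.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Sigma=\mathbb T\setminus\bigcup E_i$. Its double has genus $n+1$ and an anticonformal involution $\iota$ with fixed set $\bigcup\pa E_i$. The doubled rings are disjoint annuli of moduli at least $\tau_i/\pi$. Apply Theorem~\ref{t:strebel} to the curves $\pa E_i$ with $m_i=\tau_i/\pi$. Then $c\ge1$.

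By uniqueness, $\iota$ preserves the flat metric $|\varphi|$ and each cylinder. On a cylinder it reverses orientation and preserves the oriented homotopy class of the core curve. It is therefore the reflection in the middle circle composed with a rotation. The cylinder is connected and invariant, so it meets the fixed set, and the rotation is trivial. Hence the middle circle of the $i$-th cylinder is $\pa E_i$. The half lying in $\Sigma$ has modulus $c\tau_i/2\pi$. Let $\mathcal F_i$ be the union of this half with $\overline{E_i}$.

The flat coordinates on the half cylinders give (1). They also give (2), with $s$ proportional to $|\varphi|$-length. The vertices are zeros of $\varphi$, so they have degree at least $3$. Euler's formula on $\mathbb T$ then bounds the number of edges by $3n$.
\end{proof}

Write $z_i=\sum_{k\in\mathbb Z}a_{i,k}\zeta^k$. Define $h_i>0$ by $e^{-4h_i}=1.06\,x_i$, and put
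\[
r_i=\min\{|a_{i,1}|/j,\,1\},\qquad \mathcal R_i=\pi\sum_{k\ne0,1}k\big(1-e^{-2kh_i}\big)|a_{i,k}|^2 .
\]
Every term of $\mathcal R_i$ is nonnegative.

\begin{lem}\label{l:face}
We have $|\mathcal F_i|\ge G_i-0.06\,(H-G_i)_++0.06\,H(1-r_i)+\mathcal R_i$.
\end{lem}

\begin{proof}
We drop the index $i$. The curve $z(|\zeta|=\rho)$ encloses the area $\pi\sum k|a_k|^2\rho^{2k}$. Hence
\[
|\mathcal F|=\pi\sum k|a_k|^2,\qquad G\le\widetilde G:=\pi\sum kx^{k-1}|a_k|^2 .
\]
Let $B=\pi\sum_{k\ge2}kx^{k-1}|a_k|^2$. Then $\pi|a_1|^2\ge G-B$, so
\[
H(1-r)\le H(1-r^2)=(H-\pi|a_1|^2)_+\le(H-G)_++B .
\]
For $k\ge2$ we have $1.06\,x^{k-1}\le(1.06x)^{k/2}=e^{-2kh}$. For $k\le-1$ we have $x^{k-1}\ge e^{-2kh}$. Comparing coefficients gives $|\mathcal F|-\widetilde G-0.06B\ge\mathcal R$, and the lemma follows.
\end{proof}

\subsection{Test functions on an edge}

To bound $\sum\mathcal R_i$ from below we use two functions on each edge. The odd function detects that its two sides curve in opposite directions, and the even function detects a mismatch between their tangents. Let $c_1=0.18$ and $c_l=0.22/l^2$ for $l\ge2$. On $[-\frac12,\frac12]$ define
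\[
X(s)=\sum_{l\ge1}(-1)^{l+1}c_l\sin2\pi ls,\qquad Y(s)=0.19\,(0.8\cos\pi s+0.6\cos3\pi s).
\]
Both belong to $H^1_0$. Summing the series gives
\begin{equation}\label{e:sums}
0.19^2\le\sum c_l^2,\qquad 3\pi\sum c_l^2\le0.343,\qquad \frac\pi4\sum lc_l^2\le0.03313 .
\end{equation}
We measure a side of length $\theta$ by $v=3\theta/\pi\in(0,6]$, so that the values of $v$ around a face add up to $6$. Set
\begin{gather*}
M_X(v)=\theta\int_{-1/2}^{1/2}X(s)\sin\theta s\,ds,\qquad M_Y(v)=\theta\int_{-1/2}^{1/2}Y(s)\cos\theta s\,ds,\\
L(v)=0.162\,v-0.1041+0.03313\max\{1,v\}.
\end{gather*}
Note that $L(v)\le0.178\,v$ on $(0,6]$.

\begin{lem}\label{l:moments}
For $0<v\le6$, both $jM_X(v)$ and $jM_Y(v)$ are at least $\max\{L(v),0\}$.
\end{lem}

\begin{proof}
Termwise integration and the product formula for the sine give
\begin{equation}\label{e:MX}
M_X=\sum_lc_l\frac{4\pi l\,\theta\sin(\theta/2)}{4\pi^2l^2-\theta^2}=\frac{\pi v^2}{18}\sum_l\frac{c_l}l\prod_{k\ge1,\,k\ne l}\Big(1-\frac{v^2}{36k^2}\Big).
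\end{equation}
All terms are nonnegative, and the product is at least $1-\frac{v^2}{36}(\frac{\pi^2}6-l^{-2})$. Since $\sum c_l/l=0.224452\ldots$ and $\sum c_l/l^3=0.188124\ldots$, we obtain
\[
jM_X\ge0.0942\,v^2-0.00212\,v^4 .
\]
This quartic exceeds its tangent line at $v_0$ by
\[
(v-v_0)^2\big[0.0942-0.00212\,(v^2+2vv_0+3v_0^2)\big],
\]
which is nonnegative for $0\le v\le5$ and $0\le v_0\le1.1$. The choices $v_0=0.89$ and $v_0=1.1$ give
\[
jM_X\ge0.16169\,v-0.07063,\qquad jM_X\ge0.1959\,v-0.1047 .
\]
The first line lies above $L$ on $[0,1]$, and the second on $[1,5]$. For $5\le v\le6$ we keep only the term $l=1$ in \eqref{e:MX}. Its product is at least $\prod_{k\ge2}(1-k^{-2})=\frac12$, so $jM_X\ge0.037\,v^2\ge L$.

With $w=\theta^2/\pi^2\in(0,4]$, the product formula for the cosine gives
\[
\frac{M_Y}{0.19\,\theta}=\frac{(10.8+2w)\cos(\theta/2)}{9\pi(1-w)(1-w/9)}=\frac{10.8+2w}{9\pi}\prod_{k\ge5\text{ odd}}\Big(1-\frac w{k^2}\Big).
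\]
The right side is log-concave in $w$. It equals $1.2/\pi$ at $w=0$ and $18.8/(15\pi)$ at $w=4$, so it is at least $1.2/\pi$. Thus $jM_Y\ge0.076\,jv\ge0.18\,v\ge L$.
\end{proof}

On each edge we will choose $p,p'\in\mathbb C$ with $|p|^2+|p'|^2=1$ and set $\psi=pX+p'Y$. This defines a function on the graph that vanishes at the vertices. Its pullback $\psi_i=\sum_k\psi_{i,k}e^{\ii k\alpha}$ to the unit circle of the $i$-th face lies in $H^1$.

\begin{lem}\label{l:energy}
For every choice of the coefficients $p,p'$ and every face,
\[
\frac\pi2\sum_{k\ne0}k\coth(kh_i)\,|\psi_{i,k}|^2\le0.343\,b(x_i)+0.03313\sum_{\text{sides of }\mathcal F_i}\max\{1,v\}.
\]
\end{lem}

\begin{proof}
Write $h=h_i$. By the Dirichlet principle, the left side is at most one quarter of the energy of any extension of $\psi_i$ to $\{(\alpha,y):0<y<h\}$ that vanishes at $y=h$. We build the extension over each side separately, with zero values on the vertical boundaries.

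Over a side of length $\theta$, let $e_l(y)=\sinh(2\pi l(h-y)/\theta)/\sinh(2\pi lh/\theta)$. Extend $X$ by multiplying its $l$-th term by $e_l$. The energy is
\[
\mathcal E=\pi\sum_llc_l^2\coth(6lh/v).
\]
Extend $Y$ as $Ye_1$. Since $\int Y'^2\le4\pi^2\int Y^2$, its energy is at most $0.19^2\pi\coth(6h/v)$. This is at most $\mathcal E$, by \eqref{e:sums} and because $y\coth y$ increases. The two extensions have opposite parity in $s$, so the extension of $pX+p'Y$ also has energy at most $\mathcal E$.

As $y\coth y$ increases and $y(\coth y-1)$ decreases, we have
\begin{gather*}
\coth(y/v)\le\max\{1,v\}+v(\coth y-1),\\
l(\coth6lh-1)\le\coth6h-1=2b(x_i).
\end{gather*}
Thus $\frac14\mathcal E\le0.03313\max\{1,v\}+0.343\,b(x_i)\,v/6$ by \eqref{e:sums}. Now sum over the sides.
\end{proof}

\begin{lem}\label{l:phase}
The coefficients $p,p'$ can be chosen so that
\[
2\pi\Re\sum_i\overline{\psi_{i,1}}\,a_{i,1}\ge\sum_i\ \sum_{\text{sides of }\mathcal F_i}r_iL(v).
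\]
\end{lem}

\begin{proof}
The left side equals $\Re\sum_i\int\overline{\psi_i}\,a_{i,1}e^{\ii\alpha}d\alpha$. Consider an edge whose sides have sizes $v,v'$ and belong to faces $i,i'$, possibly equal. Put $Z=a_{i,1}e^{\ii\alpha_0}$ and $Z'=a_{i',1}e^{\ii\alpha_0'}$. By Lemma~\ref{l:tiling}(2), the edge contributes
\[
\Re\Big[\ii\,\overline p\,\big(ZM_X(v)-Z'M_X(v')\big)+\overline{p'}\,\big(ZM_Y(v)+Z'M_Y(v')\big)\Big].
\]
The maximum over $p,p'$ is the square root of
\[
|ZM_X(v)-Z'M_X(v')|^2+|ZM_Y(v)+Z'M_Y(v')|^2 .
\]
For fixed $|Z|,|Z'|$ this is affine in $\Re(Z\overline{Z'})$, so it is smallest when $Z,Z'$ point in opposite directions or in the same direction. In the first case we keep the first term, and in the second case the second term. Since $|Z|\ge jr_i$ and $|Z'|\ge jr_{i'}$, Lemma~\ref{l:moments} shows that the contribution is at least $r_iL(v)+r_{i'}L(v')$.
\end{proof}

\subsection{Proof of Proposition \ref{p:rings}}

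Choose $\psi$ as in Lemma~\ref{l:phase}. Each edge is traversed twice, in opposite directions. On its two sides the maps $z_i$ differ by a constant, and $\psi$ vanishes at its ends. Hence $\sum_i\oint z_i\,d\overline{\psi_i}=0$ and $\sum_i\oint\psi_i\,d\overline{\psi_i}=0$. In Fourier coefficients,
\begin{equation}\label{e:cancel}
\sum_{i,k}k\,\overline{\psi_{i,k}}\,a_{i,k}=0,\qquad\sum_{i,k}k\,|\psi_{i,k}|^2=0 .
\end{equation}
For $k\ne0$, completing the square gives
\[
k\big(1-e^{-2kh_i}\big)|a_{i,k}|^2\ge-2k\Re\big(\overline{\psi_{i,k}}\,a_{i,k}\big)-\frac k2(1+\coth kh_i)|\psi_{i,k}|^2 .
\]
Sum this over $i$ and $k\ne0,1$. Including $k=1$ in the last term only lowers the right side, so \eqref{e:cancel} yields
\[
\sum_i\mathcal R_i\ge2\pi\Re\sum_i\overline{\psi_{i,1}}\,a_{i,1}-\frac\pi2\sum_i\sum_{k\ne0}k\coth(kh_i)|\psi_{i,k}|^2 .
\]
We apply Lemmas~\ref{l:energy} and~\ref{l:phase}, together with $r_iL(v)\ge L(v)-0.178\,(1-r_i)v$:
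\[
\sum_i\mathcal R_i\ge\sum_{\text{all sides}}(0.162\,v-0.1041)-1.068\sum_i(1-r_i)-0.343\sum_ib(x_i).
\]
There are at most $6n$ sides, and their sizes add up to $6n$. So the first sum on the right is at least $6n(0.162-0.1041)=0.3474\,n$. Finally, sum Lemma~\ref{l:face} over $i$, and use $\sum|\mathcal F_i|=|S|$ and $0.06H>1.068$. \qed

\subsection{Proof of Theorem \ref{t:pack}}

Let $\lambda>\max_i\lambda_1(D_i)$. Replace each $D_i$ by a connected, smoothly bounded subdomain whose first eigenvalue is still below $\lambda$, and rescale so that $\lambda=1$. The rings of Proposition~\ref{p:cell} satisfy $G_i-0.343\,b(x_i)\ge H-\eta_i$, and hence $(H-G_i)_+\le\eta_i$. Proposition~\ref{p:rings} gives
\[
|S|-nH\ge0.3474\,n-1.06\sum_i\eta_i\ge0.2732\,n-0.5375\sum_i(|D_i|-H).
\]
The last sum is at most $|S|-nH$. Therefore
\[
\frac{|S|}n\ge H+\frac{0.2732}{1.5375}>18.346 .
\]
Undoing the scaling and letting $\lambda$ decrease to $\max_i\lambda_1(D_i)$ proves the theorem. \qed

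\section{Estimates on bulk and boundary nodal domains}\label{s:count}

We return to the setting of Section~\ref{s:class}. The domain $\Omega$ is $K$-admissible of unit area, $\mu\ge1$, and $u$ is a Neumann eigenfunction with eigenvalue at most $\mu$.

\begin{prop}[Number of bulk nodal domains]\label{p:bulk}
The function $u$ has at most $\mu/18.346+C^*\mu^{4/5}$ bulk nodal domains.
\end{prop}

\begin{proof}
Fix an interior square $S$. The function $\chi_Su_D$ is Lipschitz and vanishes outside $D\cap S$, so it lies in $H_0^1(D\cap S)$. If it is nonzero and satisfies \eqref{e:class}, then $\lambda_1(D\cap S)\le\mu'$. By Theorem~\ref{t:pack}, this happens for at most $\mu'(\ell+\delta)^2/18.346$ nodal domains. There are at most $\ell^{-2}$ interior squares, so the total is at most
\[
\frac{(\mu+5\mu^{4/5})(1+\mu^{-1/5})^2}{18.346}.\qedhere
\]
\end{proof}

\begin{prop}[Number of boundary nodal domains]\label{p:bdy}
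The function $u$ has at most $C^*\mu^{4/5}$ boundary nodal domains.
\end{prop}

\begin{proof}
As $D$ ranges over the boundary nodal domains, the functions $\chi_\pa u_D$ are nonzero and live on disjoint sets. Every $f$ in their span vanishes outside $\Omega_{3\ell}$ and satisfies $\int|\nabla f|^2\le\mu'\int f^2$. Apply Lemma~\ref{l:layer} to $\Omega_{3\ell}$ with $r=(2C^*\mu')^{-1/2}\le\ell$, where $C^*$ is the constant of that lemma. If $f$ also lies in the subspace it provides, then $\int f^2\le\frac12\int f^2$, so $f=0$. The dimension of the span is therefore at most $C^*\ell\mu'\le C^*\mu^{4/5}$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:end}

It remains to compare the eigenvalue with its index.

\subsection{A lower bound on the Neumann counting function}

\begin{prop}\label{p:weyl}
If $\Omega$ is $K$-admissible of unit area and $\mu\ge1$, then
\[
\#\{k:\mu_k<\mu\}\ge\frac\mu{4\pi}-C^*\mu^{3/4}.
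\]
\end{prop}

\begin{proof}
Take a grid of mesh $s=\mu^{-1/4}$. The squares contained in $\Omega$ cover $\Omega\setminus\Omega_{2s}$ up to a null set. By Lemma~\ref{l:layer}, their number is between $(1-C^*s)s^{-2}$ and $s^{-2}$. Counting lattice points shows that each has at least $\mu s^2/4\pi-s\sqrt\mu$ Dirichlet eigenvalues below $\mu$. Extend the corresponding eigenfunctions by zero and apply the min-max principle.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

Apply Propositions~\ref{p:bulk} and~\ref{p:bdy} with $\mu=\max\{\mu_m,1\}$. If $\mu_m<1$, they give $\nu(u_m)\le C^*$. Otherwise Proposition~\ref{p:weyl} gives
\begin{equation}\label{e:index}
m\ge\frac{\mu_m}{4\pi}-C^*\mu_m^{3/4},
\end{equation}
and hence
\[
\nu(u_m)-0.685\,m\le\Big(\frac1{18.346}-\frac{0.685}{4\pi}\Big)\mu_m+C^*\mu_m^{4/5}.
\]
The coefficient of $\mu_m$ is negative, so the right side is bounded above in terms of $K$. This proves \eqref{e:main}.

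If $\nu(u_m)=m$, then \eqref{e:main} bounds $m$, and \eqref{e:index} bounds $\mu_m$. The statement about chain domains follows from Lemma~\ref{l:chain}. \qed

\subsection{Proof of Corollary \ref{c:dir}}

Let $D_1,\dots,D_n\subset\Omega$ be disjoint open sets with $\lambda_1(D_i)<\mu$, where $\mu\ge1$. Choose $f_i\in C_c^\infty(D_i)$ with Rayleigh quotient below $\mu$. The proofs of Lemma~\ref{l:class} and Proposition~\ref{p:bulk} apply to the $f_i$. When $\chi_\pa$ is selected, we have $\lambda_1(D_i\cap\Omega_{3\ell})\le\mu'$, and Faber--Krahn gives $|D_i\cap\Omega_{3\ell}|\ge H/\mu'$. Thus
\[
n\le\frac{\mu'(1+\delta/\ell)^2|\Omega|}{18.346}+\frac{\mu'|\Omega_{3\ell}|}H=\frac{\mu|\Omega|}{18.346}+o(\mu)\qquad(\mu\to\infty),
\]
because $|\Omega_{3\ell}|\to0$. This is the bound on $\mathfrak L_n(\Omega)$.

Each nodal domain of $v_m$ has first Dirichlet eigenvalue $\lambda_m(\Omega)$, and $\lambda_m(\Omega)|\Omega|\sim4\pi m$ by Weyl's law. Hence $\limsup\nu(v_m)/m\le4\pi/18.346<0.685$. \qed

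\end{document}
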